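\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\h}{\mathcal H}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}

\begin{document}
\title{A real-analytic torus whose hull contains no analytic disk}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a real-analytic two-dimensional torus in $\T^3$ that is not
polynomially convex, although its polynomial hull contains no analytic disk.
Neither the dimension of the surface nor that of the ambient torus can be
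lowered. The hull is controlled by a model for triples of commuting isometries.
We also prove a conjecture of Ahern and Sarason on nearly outer functions.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

The polynomial hull of a compact set $Y\subset\C^d$ is
\[
\widehat Y=\{x:\ |p(x)|\le \max_Y|p|\ \text{ for every polynomial }p\}.
\]
The obvious reason for it to be larger than $Y$ is the maximum principle. The
circle $\{(z,z^2):|z|=1\}$ bounds an analytic disk, which lies in its hull. The
circle $\{(z,\bar z^2):|z|=1\}$ bounds none, and is its own hull. (We write $\D$
for the open unit disk and $\T$ for its boundary. An \emph{analytic disk} is the
image of a nonconstant holomorphic map defined on $\D$.)

For real-analytic curves there is no other reason. Wermer \cite{wer58} showed
that $\widehat Y\setminus Y$ is then empty or a one-dimensional analytic variety,
and Alexander \cite{al71} extended this to compact subsets of continua of finite
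length. On the torus, such statements are tied to operator theory. Agler, Knese
and McCarthy \cite{akm} proved that the minimal polynomial of an algebraic pair of
commuting pure isometries defines a distinguished variety. They deduced that,
apart from coordinate disks, distinguished varieties are the only obstruction to
the polynomial convexity of an algebraic curve's intersection with $\T^2$. They
report a similar result of Stout for analytic subvarieties.

For irregular sets the picture breaks down. Stolzenberg \cite{sto} and Wermer
\cite{wer82} found nontrivial hulls that contain no analytic disk, and Alexander
\cite{al98} found one with $Y\subset\T^2$. Izzo, Samuelsson Kalm and Wold
\cite{isw} showed that $Y$ can be a $C^\infty$ torus in $\C^3$, and Izzo and Stout
\cite{is} that it can be any compact $C^\infty$ surface; see also \cite{aw}. These
examples hide an irregular set inside a smooth manifold. One can take, for
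instance, the graph of a suitable smooth real function whose zero set is a set
like Alexander's. No real-analytic function has such a zero set. In the
real-analytic category, Gupta \cite{gup} found a torus in $\C^3$ that is not
polynomially convex and has no attached disk, but its hull contains an analytic
annulus.

If a compact real-analytic manifold is not polynomially convex, must its hull
contain an analytic disk?

As far as we know, this has been open in every dimension greater than one. Our
main result is that the answer is no.

\medskip
\noindent{\bf Theorem~\ref{main}.} {\em There is a real-analytic function
$g:\T^2\to\T$ whose graph $M\subset\T^3$ is not polynomially convex, and such that
$\widehat M$ contains no analytic disk.}
\medskip

By \cite{wer58,al71}, no real-analytic curve has these properties, and neither does
any real-analytic subset of $\T^2$. So both dimensions in the theorem are minimal.
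Here are two consequences.

\medskip
\noindent{\bf Corollary~\ref{coriso}.} {\em There is a triple of commuting pure
isometries whose Taylor spectrum contains no analytic disk, and which extends to
commuting unitaries satisfying the real-analytic relation $U_3=g(U_1,U_2)$.}

\medskip
\noindent{\bf Corollary~\ref{corman}.} {\em Every compact real-analytic manifold
of dimension at least three has a real-analytic embedding in some $\C^d$ whose
image has a nontrivial hull containing no analytic disk.}
\medskip

We borrow two ideas. The hull is built, as in \cite{wer82}, by extracting square
roots branched over a dense set. A point of the hull is studied, as in \cite{akm},
through the pure part of the isometries attached to a measure that represents it.
The new difficulty is that Wermer's set is cut out by infinitely many
inequalities, and a real-analytic manifold cannot impose them directly. What it
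can impose is that certain rational functions, whose denominators vanish well away
from the torus, have no poles along the hull. In Section~\ref{secbound} we prove a
bound for operator-valued trigonometric polynomials that turns these conditions
into the inequalities we need.

Section~\ref{secas} is independent of the rest. It proves a conjecture of Ahern
and Sarason \cite{as} that is recorded as open in \cite{akm}.

\section{Tori and isometries}\label{sectori}

Let $\tau(z,t)$ be real-valued and real-analytic near $\T\times[-3,3]$, with
\begin{equation}\label{small}
|\tau|\le\tfrac1{10},\qquad |\partial\tau/\partial t|\le\tfrac1{10}
\qquad\text{on }\T\times[-3,3].
\end{equation}
For $(z,u)\in\T^2$, consider the equation
\begin{equation}\label{fix}
t=(\bar z+\tau(z,t))\,u+(z+\tau(z,t))\,\bar u .
\end{equation}
As a function of $t$, the right side maps $[-3,3]$ into its interior and has
derivative at most $1/5$ in modulus. So there is a unique solution $t=t(z,u)$ in
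$[-3,3]$, and it is real-analytic by the implicit function theorem. Put
\[
w=zt,\qquad h=z\tau(z,t),\qquad g(z,u)=\bar u\,\frac{z^2+h}{1+h}.
\]
The function $g$ is real-analytic, and it is unimodular because
$|z+\tau|=|1+z\tau|$. Let $M=M_\tau$ be its graph. We use coordinates $(z,u,v)$ on
$\C^3$, and regard $t,\tau,w,h$ as functions on $M$.

Multiplied by $zu$, equation \eqref{fix} says that $u$ is a root of
$(1+h)\xi^2-w\xi+(z^2+h)$. The other root is $v$. So on $M$,
\begin{equation}\label{sym}
u+v=\frac{w}{1+h},\qquad uv=\frac{z^2+h}{1+h},
\end{equation}
and therefore
\begin{equation}\label{inv}
(1-uv)(1+h)=1-z^2,\qquad (1-uv)\,w=(1-z^2)(u+v).
\end{equation}
It follows that $M$ is symmetric in $u$ and $v$, and that at most two of its
points lie over each $(z,t)$. If $|t|\le1$ there are exactly two, since
$|\bar z+\tau|>1/2$.

At any point of $\C^3$ with $uv\ne1$, we define $w$ and $h$ by \eqref{inv}. They
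are holomorphic there, and \eqref{sym} holds provided $z^2\neq1$.

By a \emph{trigonometric polynomial of degree $n$} we shall mean a function
$\sum_{|k|\le n}A_kz^k$ on $\T$, where the $A_k$ are operators on a Hilbert space
and $A_{-k}=A_k^*$. Its values are self-adjoint. We allow $A_n=0$. Comparing
Fourier coefficients shows that a bounded self-adjoint function $T$ on $\T$ has
degree $1$ if and only if $zT(z)$ is analytic.

\begin{definition}
A trigonometric polynomial $T$ of degree $1$ is \emph{admissible} if
$\|T(z)\|\le3$ on $\T$ and $\tau(z,T(z))$ also has degree $1$. We then write $W$
and $H$ for the polynomials that agree on $\T$ with $zT(z)$ and $z\tau(z,T(z))$.
\end{definition}

For example, if $\tau=0$, then $M$ is the subtorus $uv=z^2$ and the condition on
$\tau(z,T(z))$ is vacuous. The hull contains the disks $(z,\lambda z,\bar\lambda z)$,
$\lambda\in\T$. We shall perturb $\tau$ so that very few $T$ remain admissible.
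The next proposition shows that this makes the hull small.

\begin{prop}\label{model}
Let $x=(z_0,u_0,v_0)\in\widehat M\setminus M$. Then $|z_0|<1$ and $u_0v_0\ne1$.
Moreover, there are an admissible $T$ and a vector $e\neq0$ such that
\[
W(z_0)^*e=\overline{w(x)}\,e,\qquad H(z_0)^*e=\overline{h(x)}\,e .
\]
\end{prop}

\begin{proof}
Let $\mu$ be a probability measure on $M$ with $\int p\,d\mu=p(x)$ for all
polynomials $p$. Put $\kappa=(1+h)^{-1}$. As $|1-\kappa|\le1/9$ on $M$, we have there
\begin{equation}\label{geom}
1+h=\sum_{n\ge0}(1-\kappa)^n,\qquad w=(1+h)(u+v).
\end{equation}

Suppose $|z_0|=1$. Then $z=z_0$ on the support of $\mu$. If $z_0^2=1$, then
\eqref{inv} gives $u_0v_0=1$, so $x\in\T^3$ and $\mu$ is the point mass at $x$. If
$z_0^2\ne1$, then $\kappa$ agrees on the support with the polynomial
$(1-uv)/(1-z_0^2)$. By \eqref{geom}, the real function $t$ is a uniform limit of
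polynomials there. Hence $\int t^2d\mu=(\int t\,d\mu)^2$, so $t$ is constant on the
support, which thus has at most two points. Finite sets are polynomially convex.
In both cases we get $x\in M$, a contradiction.

So $|z_0|<1$, and the distribution of $z$ under $\mu$ is the Poisson measure at
$z_0$. In particular $z^2\ne1$ almost everywhere. By \eqref{inv}, $uv\neq1$ almost
everywhere, so $u_0v_0=\int uv\,d\mu\ne1$.

Let $\h$ be the closure of the polynomials in $L^2(\mu)$. As $r\uparrow1$, the
functions
\[
\frac{1-uv}{1-rz^2}=\kappa\,\frac{1-z^2}{1-rz^2}
\]
converge boundedly to $\kappa$ almost everywhere. So $\kappa\h\subset\h$, and by
\eqref{geom} the space $\h$ is invariant under $w$ and $h$. The Wold decomposition
of multiplication by $z$ is
\[
\h=\h_0\oplus\h_1,\qquad \h_0=\bigcap_{n\geq 0} z^n\h,\qquad
\h_1=\bigoplus_{n\ge0}z^n\E,\qquad \E=\h\ominus z\h .
\]

Let $f$ be either $t$ or $\tau$. Then $\h_0$ is invariant under $zf$ and $\bar z$,
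and hence under $f$. Since $f$ is real, $\h_0$ reduces both $f$ and $z$ on
$L^2(\mu)$. Therefore $\h_1$ is invariant under $zf$, and
$\bigoplus_{n\in\Z}z^n\E$ is invariant under $f$.

Identify these last two spaces with $H^2\otimes\E$ and $L^2(\T)\otimes\E$. As $f$
commutes with $z$, it acts as multiplication by a bounded self-adjoint operator
function. This function becomes analytic when multiplied by $z$, so it has degree
$1$. Let $T$ be the function that represents $t$. Approximating $\tau$ uniformly by
polynomials in $z,\bar z,t$, we see that $\tau(z,T(z))$ represents $\tau$. So $T$
is admissible.

Finally, on $\h$ the constant function $1$ is an eigenvector for the adjoint of
multiplication by any polynomial $p$, with eigenvalue $\overline{p(x)}$. By
\eqref{inv}, and because $u_0v_0\neq1$, the same is true for $w$ and $h$. Taking
$p=z$ shows that $1$ lies in $\h_1$ and corresponds to $(1-\bar z_0z)^{-1}e$ for
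some nonzero $e\in\E$. The adjoint of multiplication by $W$ sends this vector to
$(1-\bar z_0z)^{-1}W(z_0)^*e$, and likewise for $H$. The result follows.
\end{proof}

\section{A bound for trigonometric polynomials}\label{secbound}

The construction rests on the following lemma. In the presence of a divisibility
condition, a lower bound implies an upper bound.

\begin{lemma}\label{bound}
Let $9/10\le c<1$. Let $P$ and $R$ be trigonometric polynomials of degrees $2$ and
$1$ such that
\[
P(z)\ge -I,\qquad P(z)^2=|z^3-c|^2R(z)\qquad(z\in\T).
\]
Then $\|P(z)\|\le8$ on $\T$.
\end{lemma}

\begin{proof}
Let $m=\max_\T\|P\|$. If $\zeta^3=-1$, then $|\zeta^3-c|^2>3$, so
$\|R(\zeta)\|\le m^2/3$. Since $R$ has degree $1$,
\[
R(z)=\frac13\sum_{\zeta^3=-1}(1+z\bar\zeta+\bar z\zeta)\,R(\zeta),
\]
and so $\|R\|\le m^2$ on $\T$. If $\zeta^3=1$, it follows that
\[
\|P(\zeta)\|^2=(1-c)^2\|R(\zeta)\|\le m^2/100 .
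\]
As $P$ has degree $2$, its mean over $\T$ equals its mean over the cube roots of
$1$. This mean therefore has norm at most $m/10$.

For a unit vector $\xi$, the function $1+\langle P(z)\xi,\xi\rangle$ is
nonnegative. So each of its five Fourier coefficients is bounded by its mean, which
is at most $1+m/10$. Thus
\[
-1\le\langle P(z)\xi,\xi\rangle\le4+m/2 .
\]
This gives $m\le4+m/2$, that is, $m\le8$.
\end{proof}

\section{The construction}\label{seccon}

We first define a Wermer-type set $X$ in infinitely many variables. We then
encode all of its equations in the single function $\tau$.

Choose a dense sequence $b_0,b_1,\dots$ in $\D$, and numbers $c_0<c_1<\cdots$ in
$[0.9,\,0.95]$. Put
\[
S_j(z)=\tfrac18\,z(z-b_j)(1-\bar b_jz),\qquad D_j(z)=(z^3-c_j)(1-c_jz^3).
\]
For positive constants $L_j$, consider the equations
\begin{equation}\label{rec}
L_j\,\bigl(w_j^2-S_j(z)\bigr)^2=D_j(z)\,(w_{j+1}+z),\qquad j\ge0.
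\end{equation}
Let $X$ be the set of solutions $(z,w_0,w_1,\dots)$ with $|z|\le1$ and
$|w_j|\le3$ for all $j$. On $X$ we have
\begin{equation}\label{thin}
|w_j^2-S_j(z)|\le4L_j^{-1/2}.
\end{equation}

Choose $L_0,L_1,\dots$ successively, so large that the following hold.
\begin{itemize}
\item[(a)] $L_n\ge n+512(1-|b_n|)^{-4}$.
\item[(b)] Suppose that $|z|\le1$, and that $(w_0,\dots,w_n)$ satisfies \eqref{rec}
for $j<n$ and \eqref{thin} for $j=n$. Then it is within $4^{-n}$, in each
coordinate, of a solution of the same $n$ equations, with the same $z$, for which
$w_n^2=S_n(z)$.
\end{itemize}
Condition (b) can be met because, after division by $L_j$, equation \eqref{rec} is
a monic quartic for $w_j$. The roots of a monic polynomial depend uniformly
continuously on bounded coefficients.

Now solve \eqref{rec} in the other direction, starting from $w_0=w$. This gives
functions $w_j(z,w)$ that are polynomials in $w$ with coefficients rational in $z$.
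Let $Z_j=\{z:z^3=c_j\}$, and let $Z$ be the closure of $\bigcup_j Z_j$. This is a
countable compact subset of $\D$. The open set
\[
\Omega=\{|z|<1.01\}\setminus Z
\]
is connected and contains $\T$. No $D_j$ vanishes on it, so every $w_j$ is
holomorphic on $\Omega\times\C$.

For $z\in\T$ put $t_j(z,t)=\bar z\,w_j(z,zt)$ and $\sigma_j(z)=|z-b_j|^2/8$. Then
$t_0=t$, and \eqref{rec} becomes
\begin{equation}\label{real}
L_j\,(t_j^2-\sigma_j)^2=|z^3-c_j|^2\,(t_{j+1}+1).
\end{equation}
So each $t_j$ is real on $\T\times\R$. We shall take
\begin{equation}\label{tau}
\tau=\sum_{i\ge1}\varepsilon_i\,t_i
\end{equation}
for a rapidly decreasing sequence of positive numbers $\varepsilon_i$.

To specify it we need some notation. Each $a\in\bigcup_j Z_j$ is the center of a
closed disk $B_a\subset\D$ that contains no other point of $Z$. For $j\ge1$, choose
$r_j$ so that $\|w_j(z,A)\|\le r_j$ whenever $a\in Z_{j-1}$, $z\in\partial B_a$, and
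$A$ is an operator of norm at most $3$. For $i>j$, iterating \eqref{rec} gives
\[
w_i=Q_{ij}(z,w_j),
\]
where $Q_{ij}$ is a polynomial in its second variable. The poles of its
coefficients in $\D$ lie in $Z_j\cup\dots\cup Z_{i-1}$, so the coefficients are
holomorphic on $B_a$ for $a\in Z_{j-1}$.

Choose $\varepsilon_1,\varepsilon_2,\dots$ successively, with
$0<\varepsilon_i\le4^{-i}$, so small that the following hold.
\begin{itemize}
\item[(c)] $|\varepsilon_iw_i|\le2^{-i}$ on the $i$th member of a fixed compact
exhaustion of $\Omega\times\C$. Also $\varepsilon_it_i$ and
$\varepsilon_i\,\partial t_i/\partial t$ are bounded by $2^{-i}/10$ on
$\T\times[-3,3]$.
\item[(d)] For $1\le j<i$, $a\in Z_{j-1}$ and $z\in B_a$, the map
$A\mapsto(\varepsilon_i/\varepsilon_j)\,Q_{ij}(z,A)$ is bounded by $2^{-i}$, and has
Lipschitz constant at most $2^{-i}$, on the operators of norm at most $r_j+2$.
\end{itemize}
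The estimates in (d) involve only the absolute values of the coefficients of
$Q_{ij}$, so they can be made independent of the Hilbert space. By (c), the
function $\tau$ is real-analytic on $\T\times\R$ and satisfies \eqref{small}. From
now on, $M$ is the corresponding torus $M_\tau$.

\begin{lemma}\label{poles}
Let $T$ be admissible, and put $W_j(z)=w_j(z,W(z))$. Then each $W_j$ is a
polynomial. On $\overline\D$ we have $\|W_j\|\le3$ and
$H=\sum_{j\ge1}\varepsilon_jW_j$.
\end{lemma}

\begin{proof}
By (c) and the Riesz functional calculus, $\sum\varepsilon_iW_i$ converges locally
uniformly on $\Omega$. Its sum equals $H$ on $\T$, and hence on all of $\Omega$.

We show by induction that the rational function $W_j$ has no pole in
$\overline\D$. This is clear for $W_0=W$. Suppose it holds for
$W_0,\dots,W_{j-1}$. By \eqref{rec}, a pole of $W_j$ in $\overline\D$ must be a
point $a\in Z_{j-1}$.

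Let $\mathfrak B$ be the Banach algebra of continuous operator functions on
$\partial B_a$. Let $\mathfrak A$ be the closed subalgebra of those that extend
holomorphically inside. On the ball of radius $r_j+2$ in $\mathfrak B$, define
\[
\Phi(A)(z)=\sum_{i>j}\frac{\varepsilon_i}{\varepsilon_j}\,Q_{ij}(z,A(z)).
\]
By (d), $\Phi$ is bounded by $1/2$, has Lipschitz constant at most $1/2$, and takes
elements of $\mathfrak A$ to elements of $\mathfrak A$. The maximum principle gives
$\|W\|\le3$ on $\D$, so $\|W_j\|_{\mathfrak B}\le r_j$. The function
\[
G:=W_j+\Phi(W_j)=\varepsilon_j^{-1}\Bigl(H-\sum_{1\le i<j}\varepsilon_iW_i\Bigr)
\]
belongs to $\mathfrak A$ and has norm at most $r_j+1$. Thus $A\mapsto G-\Phi(A)$ is
a strict contraction of the ball into itself, and it preserves $\mathfrak A$. Its
unique fixed point therefore lies in $\mathfrak A$. That fixed point is $W_j$, so
$W_j$ has no pole at $a$. This completes the induction.

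On $\T$, the function $T_j=\bar zW_j=t_j(z,T(z))$ is self-adjoint. By what we have
just proved it has degree $1$, and so $W_j$ is a polynomial. Now
$P=T_j^2-\sigma_j$ has degree $2$, and $P\ge-\frac12I$. By \eqref{real},
\[
P^2=|z^3-c_j|^2\,(T_{j+1}+I)/L_j .
\]
Lemma~\ref{bound} gives $\|T_j\|^2\le8+\frac12$. Hence $\|W_j\|\le3$ on $\T$, and
so on $\overline\D$. The series $\sum\varepsilon_jW_j$ now converges uniformly on
$\overline\D$, and its sum must be $H$.
\end{proof}

\begin{prop}\label{inX}
If $x\in\widehat M\setminus M$, there is a point $(z,w_0,w_1,\dots)$ of $X$ such that
\[
z(x)=z,\qquad w(x)=w_0,\qquad h(x)=\sum_{j\ge1}\varepsilon_jw_j .
\]
\end{prop}

\begin{proof}
Take $z_0$, $T$ and $e$ from Proposition~\ref{model}. The operators $W_j(z)$
commute and satisfy \eqref{rec} for $z\in\Omega$. By continuity they do so at
$z_0$. Let $\mathcal C$ be the commutative unital Banach algebra generated by the
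$W_j(z_0)$. By Lemma~\ref{poles} it contains $H(z_0)$.

Every element of the ideal generated by $W(z_0)-w(x)$ and $H(z_0)-h(x)$ has range
orthogonal to $e$. So this ideal is proper, and some character $\chi$ of
$\mathcal C$ annihilates it. By Lemma~\ref{poles}, the numbers $w_j=\chi(W_j(z_0))$
have the required properties.
\end{proof}

\section{The hull}\label{sechull}

\begin{theorem}\label{main}
There is a real-analytic function $g:\T^2\to\T$ whose graph $M\subset\T^3$ is not
polynomially convex, and such that $\widehat M$ contains no analytic disk.
\end{theorem}

\begin{proof}
Let $M$ be the torus of Section~\ref{seccon}.

(i) \emph{The hull is larger than $M$.} Let $z\in\T$, and regard \eqref{real} as
an equation for $t_j$, with $t_{j+1}\in[-1,1]$ given. By (a),
\[
0\le(t_j^2-\sigma_j)^2\le8/L_j\le\sigma_j^2 .
\]
So $t_j^2\in[0,2\sigma_j]\subset[0,1]$, and all four roots lie in $[-1,1]$. By
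descending induction, all $4^n$ roots $t$ of $t_n(z,t)=0$ lie in $[-1,1]$. Two
points of $M$ lie over each of them. Let $\mu_n$ be the probability measure on $M$
obtained by averaging over these two points, over the roots counted with
multiplicity, and over $z\in\T$.

Let $p$ be a polynomial in $z,w_0,\dots,w_k$. View it as a function on $M$ by
setting $w_j=zt_j$, and let $n\geq k$. Equation \eqref{rec} is a monic quartic in
$w_j$, up to a constant factor, and its coefficients are polynomials in $z$ and
$w_{j+1}$. Sum $p$ over the four values of $w_0$, then over the four values of
$w_1$, and so on, and finally set $w_n=0$. By the theorem on symmetric functions,
the result is a polynomial in $z$. Hence
\begin{equation}\label{trace}
\int zp\,d\mu_n=0 .
\end{equation}

Now let $F(z,u,v)$ be any polynomial. Its symmetrization in $u$ and $v$ is a
polynomial in $z$, $u+v$ and $uv$. On $M$ the series $h=\sum\varepsilon_jw_j$
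converges uniformly, and $|h|\le1/10$. So, by \eqref{sym}, the symmetrization is a
uniform limit on $M$ of functions $p$ as above. Each $\mu_n$ is symmetric in $u$
and $v$, so \eqref{trace} gives $\int zF\,d\mu_n\to0$. Therefore
\[
\max_M|1-zF|\ge1 .
\]
Thus $z$ is not invertible in the uniform closure of the polynomials on $M$. Some
character of that algebra annihilates $z$, which means that $\widehat M$ has a
point with $z=0$.

(ii) \emph{The hull contains no disk.} Suppose that $\varphi:\D\to\widehat M$ is
holomorphic and nonconstant. Its image cannot lie in $\T^3$, so after passing to a
smaller disk we may assume that it misses $M$. By Proposition~\ref{model}, the
functions $w$ and $h$ are holomorphic along $\varphi$, and \eqref{sym} holds there.

Suppose first that $z$ is constant along $\varphi$. By Proposition~\ref{inX},
condition (b), and the bound $\varepsilon_j\le4^{-j}$, the values of $w$ are
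covered by $2\cdot4^n$ disks of radius $2\cdot4^{-n}$. The same is true of the
values of $h$. As $n$ is arbitrary, both sets of values have area zero. So $w$ and
$h$ are constant, and by \eqref{sym} so is $\varphi$. This is a contradiction.

Hence $z$ is nonconstant, and part of the image can be parametrized by $z$ in a
neighborhood of a closed disk $B\subset\D\setminus(Z\cup\{0\})$. Write $w=f(z)$ on
this part. The functions $f_j(z)=w_j(z,f(z))$ are holomorphic near $B$. No $D_j$
vanishes on $B$, so $(z,f_0(z),f_1(z),\dots)$ must be the point of $X$ given by
Proposition~\ref{inX}. By \eqref{thin},
\[
|f_j^2-S_j|\le4L_j^{-1/2}\qquad\text{on }B .
\]
Let $j\to\infty$ along a sequence for which $b_j$ tends to the center of $B$. Then
$|S_j|$ is eventually bounded below on $\partial B$, while $L_j\to\infty$. For
large $j$ in this sequence, Rouch\'e's theorem shows that $f_j^2$ has as many zeros
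in $B$ as $S_j$, namely one, counted with multiplicity. But the zeros of a square
have even order.
\end{proof}

Recall that an isometry is \emph{pure} if the ranges of its powers have zero
intersection.

\begin{cor}\label{coriso}
There is a triple of commuting pure isometries whose Taylor spectrum contains no
analytic disk, and which extends to commuting unitaries satisfying the
real-analytic relation $U_3=g(U_1,U_2)$.
\end{cor}

\begin{proof}
Take $x\in\widehat M\setminus M$, and use the notation from the proof of
Proposition~\ref{model}. The space $\h_0$ is invariant under $u$ and $v$. It
reduces $z$ and $\tau$, and so by \eqref{sym} it reduces $uv$. Hence it reduces $u$
and $v$. Multiplication by $(z,u,v)$ therefore defines a triple $V$ of commuting
isometries on $\h_1\neq0$, with the required unitary extension on $L^2(\mu)$. Since
$\|p(V)\|\le\max_M|p|$ for all polynomials $p$, the Taylor spectrum of $V$ lies in
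$\widehat M$.

Clearly $V_1$ is pure. Suppose that $\K=\bigcap_n u^n\h_1$ is nonzero. It is
invariant under $z,u,\bar u$ and $v$, and there is a unit vector $\xi$ in
$\K\ominus z\K$. Then
\[
\int z^nu^k\,|\xi|^2d\mu=0=\int z^nu^kg(z,u)\,|\xi|^2d\mu\qquad(n\ge1,\ k\in\Z).
\]
The first equality says that the image of $|\xi|^2\mu$ on $\T^2$ is the product of
normalized arc length and some measure $\nu$. The second then says that
$g(\cdot,u)$ is in the disk algebra for $\nu$-almost every $u$. The graph of such a
function is an analytic disk in $\widehat M$, which is impossible. So $V_2$ is
pure, and by the symmetry of $M$ so is $V_3$.
\end{proof}

\begin{cor}\label{corman}
Every compact real-analytic manifold of dimension at least three has a
real-analytic embedding in some $\C^d$ whose image has a nontrivial hull containing
no analytic disk.
\end{cor}

\begin{proof}
Call the manifold $N$. By \cite{gra} we may assume that it is a real-analytic
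submanifold of $\R^k$, with coordinates $y_1,\dots,y_k$. Choose a real-analytic
two-torus $\Sigma$ inside a chart of $N$. We use Cartan's Theorems A and B in their
real-analytic form \cite{car}. They show that the ideal sheaf of $\Sigma$ is
generated by finitely many real-analytic functions $\rho_i:N\to\R$, and that a
real-analytic diffeomorphism of $\Sigma$ onto $M$ extends to a real-analytic map
$F:N\to\C^3$.

The map with components $F$, $\rho_i$ and $\rho_iy_j$ is an embedding. Indeed, off
$\Sigma$ the point $y$ can be recovered by division. On $\Sigma$, the common kernel
of the $d\rho_i$ is the tangent space of $\Sigma$, and $F|_\Sigma$ is an embedding.

A real-valued coordinate is constant on the support of any representing measure.
So the hull of the image is the union of the hulls of the joint level sets of the
functions $\rho_i$ and $\rho_iy_j$. These level sets are single points, except for
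$M\times\{0\}$. The real coordinates are also constant on any analytic disk in the
hull, so such a disk would lie in $\widehat M\times\{0\}$. Now apply
Theorem~\ref{main}.
\end{proof}

\section{Nearly outer functions}\label{secas}

Let $A$ be a hypo-Dirichlet algebra on a compact space $Y$. This means that the
closure of $\operatorname{Re}A$ has finite codimension $\ell$ in $C_\R(Y)$, and that
$\log|A^{-1}|$ spans a dense subspace. Fix a character $\phi$, and let $m$ be the
probability measure with $\log|\phi(a)|=\int\log|a|\,dm$ for all invertible $a$.
Let $H^2$ and $H^2_0$ be the closures of $A$ and $\ker\phi$ in $L^2(m)$.

The following was conjectured by Ahern and Sarason \cite{as}; see
\cite[Section 3]{akm}. Tumarkin and Khavinson \cite{tk} had proved it for planar
domains. For finite Riemann surfaces, finite codimension was obtained in
\cite{akm}. We use an extremal problem of the kind studied by Widom \cite{wid}, and
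replace the count of the zeros of a differential by linear algebra.

\begin{theorem}
If $\omega\ge0$, and $\omega$ and $\log\omega$ are in $L^1(m)$, then $\omega=|F|^2$
for some $F\in H^2$ such that $\overline{AF}$ has codimension at most $\ell$ in
$H^2$.
\end{theorem}

\begin{proof}
We need three facts from \cite{as}; see also \cite[Chapters IV and V]{gam}.
\begin{itemize}
\item[(1)] Every representing measure for $\phi$ has the form $\rho m$, with $\rho$
bounded and $\log\rho\in L^1(m)$.
\item[(2)] $L^2(m)=H^2\oplus\overline{H^2_0}\oplus(N+iN)$, where the bar denotes
complex conjugation, and $N$ is a space of bounded real functions of dimension at
most $\ell$.
\item[(3)] If $s\in L^1(m)$ is real, annihilates $N$, and $e^s\in L^2(m)$, then
$e^s=|G|$ for some $G\in H^2$ with $AG$ dense in $H^2$.
\end{itemize}
Choose $s\in C_\R(Y)$ so that $\frac12\log\omega-s$ annihilates $N$. By (3), there is
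a $G$ with $|G|^2=\omega e^{-2s}$ and $AG$ dense in $H^2$. It suffices to find
$f\in H^2$ with $|f|=e^s$ and $\dim(f^{-1}H^2/H^2)\le\ell$. For then $F=fG$ has the
right modulus, and $AF$ is dense in $fH^2$.

Let $\gamma=\sup\{|\phi(a)|:a\in A,\ |a|\le e^s\}$, which is positive. By the
Hahn--Banach theorem, $\phi$ is represented by a complex measure $\nu$ with
$\int e^sd|\nu|=\gamma$. Take $a_n\in A$ with $|a_n|\le e^s$ and
$\phi(a_n)\to\gamma$. Let $f$ be a weak-star cluster point of $(a_n)$ in
$L^\infty(m+|\nu|)$. Then $f\in H^2$, $|f|\le e^s$, and
\[
\int af\,d\nu=\gamma\,\phi(a)\qquad(a\in A).
\]
Taking $a=1$ gives $f\nu=e^s|\nu|$. So $f\nu/\gamma$ is a representing measure
$\rho m$. By (1), $\rho>0$ and $|f|=e^s$ almost everywhere with respect to $m$, and
$\nu$ has a bounded density.

Let $\mathcal R$ be the space of real functions in $f^{-1}H^2$. If $k\in\mathcal R$
and $a\in\ker\phi$, then
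\[
\gamma\int ak\rho\,dm=\int a\,(fk)\,d\nu=0 .
\]
By (2), $k\rho\in\R\oplus N$, and so $\dim_\R\mathcal R\le\ell+1$. As $\mathcal R$
contains the real constants, its image in $\mathcal Q=f^{-1}H^2/H^2$ has real
dimension at most $\ell$.

By (2) again, a real function in $L^2(m)$ is orthogonal to $N$ exactly when it is the
imaginary part of a function in $H^2$. Hence the image of $\mathcal R$ is the
kernel of the real-linear map $\mathcal Q\to N$ that sends the class of $k$ to the
projection of $\operatorname{Im}k$ onto $N$. Therefore $\dim_\R\mathcal Q\le2\ell$,
as required.
\end{proof}

\section{Algebraic manifolds}

Our torus depends on infinitely many conditions. If the series \eqref{tau} is cut
off after $n$ terms, the torus becomes semialgebraic, and its hull contains a curve
lying over $w_n=0$. We do not know whether finitely many conditions can suffice.

\begin{question}
If a compact real algebraic manifold in $\C^d$ is not polynomially convex, must its
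hull contain an analytic disk? Is this so at least for algebraic subsets of $\T^3$?
\end{question}

The construction also needs a third coordinate to carry $\tau$.

\begin{question}
Can a compact real-analytic surface in $\C^2$, possibly with boundary, have a
nontrivial hull that contains no analytic disk?
\end{question}

\end{document}
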